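\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{assumptionH}{Assumption (H)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Cc}{\mathrm{C}_0^\infty}
\newcommand{\one}{\mathbf{1}}
\newcommand{\les}{\lesssim}
\renewcommand{\L}{\mathrm{L}}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
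\DeclareMathOperator{\dom}{dom}

\title[Singular integrals on intrinsic Lipschitz graphs]{A second order approach to singular integrals\\ on intrinsic Lipschitz graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Riesz transform of the Heisenberg group $\He^n$, $n\geq 2$, is $\L^2$-bounded on every intrinsic Lipschitz graph of codimension one. More generally, this is true in a Carnot group of any step precisely when the group does not have $\He^1$ as a quotient. In these groups, we determine all smooth homogeneous kernels that are bounded on all such graphs. The proof borrows an idea from a recent treatment of the Kato square root problem: the different scales are summed by means of the resolvents of $TT^*$, where $T$ is now a tangential gradient on the graph.
\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be a Carnot group with Lie algebra $\g=\g_1\oplus\dots\oplus\g_\nu$, dilations $\delta_r$ and homogeneous dimension $d+1$. Equip $\g_1$ with an inner product, let $X_1,\dots,X_m$, $m\geq2$, be an orthonormal basis of left-invariant vector fields, and write $\|x\|$ for the Carnot--Carath\'eodory distance of $x$ to the identity. If $d\geq2$, then the sub-Laplacian $-\sum_i X_i^2$ has a unique fundamental solution $\Phi$ that is homogeneous of degree $1-d$, see~\cite{Folland}. Its horizontal gradient $\nabla\Phi=(X_i\Phi)_i$ is the \emph{Riesz kernel}.

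Given a kernel $K$ and a hypersurface $\Gamma\subseteq\G$ that carries a measure $\mu$ comparable to $d$-dimensional Hausdorff measure, consider the truncated singular integrals
\[
S^\varepsilon_K f(x)=\int_{\|y^{-1}x\|>\varepsilon}K(y^{-1}x)f(y)\d\mu(y)\qquad(x\in\Gamma).
\]
We say that $K$ is \emph{bounded on $\Gamma$} if these operators are bounded on $\L^2(\mu)$, uniformly in $\varepsilon>0$. Our hypersurfaces are the \emph{intrinsic Lipschitz graphs} of Franchi, Serapioni and Serra Cassano~\cite{FSSC,FS}, see Definition~\ref{def:graph}. In $\R^m$ they are the usual Lipschitz graphs, and the Riesz kernel is bounded on them by the work of Coifman, McIntosh and Meyer~\cite{CMM}, which also settled the Kato square root problem in one dimension. Whether this theorem persists in the Heisenberg groups $\He^n$ is a basic question in sub-Riemannian harmonic analysis. It arose from the study of removable sets for Lipschitz harmonic functions~\cite{CM,CFO}.

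Earlier positive results ask for more than the Lipschitz condition. Chousionis, F\"assler and Orponen~\cite{CFO} treated graphs of compactly supported intrinsic $\mathrm{C}^{1,\alpha}$ functions in $\He^1$, and Chousionis, Li and Zhang~\cite{CLZ} extended the $\mathrm{C}^{1,\alpha}$ theory to groups of step two. F\"assler and Orponen~\cite{FO} showed that in $\He^1$ extra regularity in the vertical direction is enough. Then Chousionis, Li and Young~\cite{CLY-Riesz} found an intrinsic Lipschitz graph in $\He^1$ on which the Riesz kernel is \emph{not} bounded. For $n\geq2$, the same authors had proved that intrinsic Lipschitz graphs in $\He^n$ are as flat, in a square-summable sense, as Euclidean ones~\cite{CLY-SGL}. The boundedness problem for $n\geq2$ has, to our knowledge, remained open.

We solve this problem, and we do so for all Carnot groups at once. Quotient maps are always understood to commute with the dilations.

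\begin{theorem}[Riesz transform on intrinsic Lipschitz graphs]\label{thm:riesz}
Let $\G$ be a Carnot group with $d\geq2$. The Riesz kernel is bounded on every intrinsic Lipschitz graph in $\G$ if and only if $\He^1$ is not a quotient of $\G$. In particular, it is bounded on every intrinsic Lipschitz graph in $\He^n$ for $n\geq2$.
\end{theorem}

The negative half is deduced from the example in~\cite{CLY-Riesz}. The positive half is a case of a more general result. Use exponential coordinates $x=(z,t)\in\R^m\times[\g,\g]$. Call $K$ a \emph{smooth kernel} if $\{r^dK\circ\delta_r:r>0\}$ is bounded in $\mathrm{C}^\infty(\G\setminus\{0\})$. These are the Calder\'on--Zygmund estimates of all orders. The $t$-variable has homogeneous dimension $d+1-m<d$, so the integral
\[
\overline K(z):=\int K(z,t)\d t\qquad(z\neq0)
\]
converges absolutely.

\begin{theorem}[General kernels]\label{thm:main}
Suppose that $\He^1$ is not a quotient of $\G$. Let $K$ be a smooth kernel for which $\overline K$ is odd, and let $\Gamma$ be an intrinsic $\lambda$-Lipschitz graph. Then, for $1<p<\infty$,
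\[
\Big\|\sup_{\varepsilon>0}|S_K^\varepsilon f|\Big\|_{\L^p(\mu)}\les\|f\|_{\L^p(\mu)}\qquad(f\in\L^p(\mu)),
\]
with a constant that depends on $\Gamma$ only through $\lambda$. Conversely, if a smooth kernel $K$ is homogeneous of degree $-d$ and bounded on all intrinsic Lipschitz graphs, then $\overline K$ is odd.
\end{theorem}

The theorem covers kernels with $K(x^{-1})=-K(x)$ as well as kernels with $K(-z,t)=-K(z,t)$. It has the expected consequence for removability.

\begin{corollary}\label{cor:removable}
Suppose that $d\geq2$ and that $\He^1$ is not a quotient of $\G$. Let $Z$ be a compact subset of an intrinsic Lipschitz graph with positive $d$-dimensional Hausdorff measure. Then some Lipschitz function on $\G$ is harmonic in $\G\setminus Z$ but not in $\G$.
\end{corollary}

Let us locate the difficulty. The $T(1)$ theorem reduces Theorem~\ref{thm:main} to a testing estimate
\begin{equation}\label{eq:intro}
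\int_{B(x_0,R)}\Big|\sum_{r\leq R}h_r\Big|\d\mu\les R^d,
\end{equation}
where $r$ is dyadic and the \emph{principal part} $h_r$ is the image of the constant function $1$ under the piece of the operator at scale $r$. Flatness of $\Gamma$ controls $\sum_r|h_r|^2$, so what is missing is orthogonality between the scales. In Euclidean space, Tolsa~\cite{Tolsa} derived it from antisymmetry of the kernel, but the Heisenberg Riesz kernel is not antisymmetric. Fourier analysis on $\Gamma$ is not available either: the graph parametrization need not be Lipschitz, and the tangential derivatives have merely measurable coefficients.

Bechtel, Hutcheson, Schmatzler, Tasci and Wittig~\cite{BHSTW} faced the lack of a Fourier transform in the Kato square root problem on open sets. They smooth vector fields with the resolvents of $M=TT^*$, where $T$ is the gradient, and rely on the identity
\begin{equation}\label{eq:intro-intertwining}
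(1+r^2M)^{-1}Tf=T(1+r^2T^*T)^{-1}f.
\end{equation}
Their construction needs only that $T$ is closed and densely defined. We apply it to a tangential gradient $T$ on $\Gamma$, which we build from the linear relations among the commutators $[X_i,X_j]$. Our main task is then to put the principal part into divergence form,
\[
h_r=rT^*F_r+E_r,
\]
where $F_r$ and $rTh_r$ are of first order, and $E_r$ is of second order, in the deviation of $\Gamma$ from a hyperplane. With $Q_r=rT^*(1+r^2M)^{-1}$, identity~\eqref{eq:intro-intertwining} and its adjoint turn this into
\[
h_r=Q_r(F_r+rTh_r)+(1+r^2T^*T)^{-1}E_r.
\]
After localization, the first terms can be summed in $\L^2$ by the spectral theorem, and the second terms are absolutely summable in $\L^1$. This gives~\eqref{eq:intro}.

The necessary flatness estimate is due to~\cite{CLY-SGL} in $\He^n$, and to Dorronsoro~\cite{Dorronsoro} in $\R^m$. Section~\ref{sec:flat} contains a short proof for all groups in Theorem~\ref{thm:main}. Hence, our positive results use only basic facts on Carnot groups, dyadic cubes and Calder\'on--Zygmund theory.

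\subsection*{Notation}
Functions are real-valued; complex kernels can be split into real and imaginary parts. Put $B(x,r)=\{y:\|x^{-1}y\|<r\}$. A \emph{dyadic} number is an element of $2^{\Z}$. A subset of $\Cc(\G)$ is \emph{bounded} if its members are supported in one compact set and their derivatives of each order are uniformly bounded. Fix $\chi\in\Cc(B(0,2))$ with $0\leq\chi\leq1$ and $\chi=1$ on $B(0,1)$, and put $\chi_r=\chi\circ\delta_{1/r}$. Write
\[
\check u(x)=u(x^{-1}),\qquad Du=2^{-d}u\circ\delta_{1/2},\qquad \big((f\mu)*u\big)(x)=\int u(y^{-1}x)f(y)\d\mu(y).
\]
Left-invariant derivatives of a convolution fall on $u$. The operator $f\mapsto(f\mu)*u$ on $\L^2(\mu)$ is denoted by $S_u$. For $\R^m$-valued $a$ and matrix-valued $F$, put $\dv a=\sum_iX_ia_i$ and $(\Div F)_i=\sum_jX_jF_{ij}$. Norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to $\mu$. Implicit constants may depend on $\G$ and its basis, on $\lambda$, and on the bounded families of functions at hand.

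\section{Geometric setup}\label{sec:geometry}

This section collects what we need about the group, the graph and the vertical hyperplanes.

\subsection{Carnot groups}
In exponential coordinates, $x^{-1}=-x$, Lebesgue measure is bi-invariant, and left-invariant vector fields are divergence-free. The map $z\colon\G\to\R^m$ is a homomorphism with $X_iz_j=\delta_{ij}$ and $|z(x)|\leq\|x\|$. Smooth functions satisfy $|u(x)-u(y)|\leq\|\nabla u\|_\infty\|x^{-1}y\|$. For $v\in\R^m$, put $X_v=\sum_iv_iX_i$.

\begin{assumptionH}
Every hyperplane $P\subseteq\g_1$ satisfies $[P,P]=\g_2$.
\end{assumptionH}

Such groups are studied in~\cite{LNPV} under the name \emph{hypergenerated}. For $n\geq2$, a hyperplane in $\R^{2n}$ is not isotropic for the symplectic form, so $\He^n$ satisfies (H).

\begin{lemma}\label{lem:quotient}
Assumption \textup{(H)} fails if and only if there is a quotient map $q\colon\G\to\He^1$. In this case, $q$ and the orthonormal basis can be chosen such that $q$ sends $X_1,X_2$ to the standard horizontal basis of $\He^1$ and $X_3,\dots,X_m$ to zero.
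\end{lemma}

\begin{proof}
Given $q$, the preimage $P\subseteq\g_1$ of a horizontal line violates (H). Conversely, let $\Lambda\neq0$ be a functional on $\g_2$ that vanishes on $[P,P]$. The skew form $\Lambda([\cdot,\cdot])$ on $\g_1$ is non-zero and has an isotropic hyperplane, so its rank is two. Let $X_3,\dots,X_m$ span its radical and normalize $\Lambda([X_1,X_2])=1$. Define $q$ on $\g_1$ as in the statement, on $\g_2$ by $V\mapsto\Lambda(V)[qX_1,qX_2]$, and by zero on the other layers. This is a surjective graded Lie algebra homomorphism.
\end{proof}

\emph{From here until the end of Section~\ref{sec:conclusion}, we assume} (H). The relations among the commutators form the space
\[
\cA:=\Big\{\omega\in\R^{m\times m}:\ \omega^\top=-\omega,\ \sum_{i,j}\omega_{ij}[X_i,X_j]=0\Big\},
\]
which we equip with the Hilbert--Schmidt inner product.

\begin{lemma}\label{lem:algebra}
\begin{enumerate}
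\item Every hyperplane $P\subseteq\g_1$ generates the Lie algebra $P\oplus[\g,\g]$.
\item There are linear maps $\Pi_\eta\colon\R^m\to\cA$, depending smoothly on $\eta\in\R^m\setminus\{0\}$, such that $(\Pi_\eta v)\eta=v-|\eta|^{-2}(\eta\cdot v)\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mathfrak p\subseteq P\oplus[\g,\g]$ be the algebra generated by $P$ and let $X\in\g_1\setminus P$. The derivation $[X,\cdot]$ maps $P$ into $\g_2\subseteq\mathfrak p$, hence it preserves $\mathfrak p$. So $\R X+\mathfrak p$ is a subalgebra that contains $\g_1$, and therefore equals $\g$.

(2) We claim that the map $\cA\ni\omega\mapsto\omega\eta$ has range $\eta^\perp$. One inclusion is skew-symmetry. For $v\perp\eta$, use (H) to write $[X_v,X_\eta]=\sum_l[X_{p_l},X_{q_l}]$ with $p_l,q_l\perp\eta$. With $p\wedge q=pq^\top-qp^\top$, the matrix $\omega=v\wedge\eta-\sum_lp_l\wedge q_l$ lies in $\cA$ and satisfies $\omega\eta=|\eta|^2v$. This proves the claim. As the rank is constant, the Moore--Penrose inverse $\Pi_\eta$ of our map is smooth in $\eta$.
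\end{proof}

\subsection{Intrinsic Lipschitz graphs}
Put $W=\{z_1=0\}$ and $\pi(x)=x\exp(-z_1(x)X_1)\in W$. We refer to the fibres $x\exp(\R X_1)$ of $\pi$ as \emph{lines}. They are permuted by left translations and dilations. The diffeomorphism $W\times\R\ni(w,s)\mapsto w\exp(sX_1)$ preserves Lebesgue measure.

\begin{definition}\label{def:graph}
A set $\Gamma\subseteq\G$ is an \emph{intrinsic $\lambda$-Lipschitz graph} if it meets every line exactly once and
\[
|z_1(x^{-1}y)|\leq\lambda\|\pi(x^{-1}y)\|\qquad(x,y\in\Gamma).
\]
Let $\Psi\colon W\to\Gamma$ be the inverse of $\pi|_\Gamma$, let $\mu$ be the image of Lebesgue measure under $\Psi$, and put $\Omega=\{y\exp(sX_1):y\in\Gamma,\ s>0\}$.
\end{definition}

Any unit vector in $\g_1$ may serve as $X_1$. We fix such a graph. The following facts are known, compare~\cite{FS,Vittone}, and we include the short argument.

\begin{lemma}[Gauss--Green formula]\label{lem:graph}
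We have $\mu(B(x,r))\approx r^d$ for $x\in\Gamma$ and $r>0$. Moreover, there are a compact convex set $\cN\subseteq\{\eta\in\R^m:\eta_1=1\}$, depending on $\Gamma$ only through $\lambda$, and a Borel map $N\colon\Gamma\to\cN$ such that
\begin{equation}\label{eq:green}
\int_\Omega\nabla u\d x=-\int uN\d\mu\qquad(u\in\Cc(\G)).
\end{equation}
\end{lemma}

\begin{proof}
The triangle inequality gives
\begin{equation}\label{eq:bilip}
\tfrac12\|\pi(x^{-1}y)\|\leq\|x^{-1}y\|\leq(1+\lambda)\|\pi(x^{-1}y)\|\qquad(x,y\in\Gamma).
\end{equation}
Since $\pi(x^{-1}\Psi(w))=\pi(x^{-1}w)$, the map $\Psi$ is continuous. So $\Omega$ is open, with boundary $\Gamma$. Integration along lines shows $X_1\one_\Omega=\mu$. In particular, $\mu$ is compatible with left translations of $\Gamma$. We may thus take $x=0$, and then $\mu(B(0,r))\approx r^d$ follows from~\eqref{eq:bilip}.

Choose $\varepsilon>0$ so small that the points $p=\exp(-(X_1\pm\varepsilon X_j))$, $j\geq2$, satisfy $\lambda\|\pi(p)\|<1=-z_1(p)$. For $x\in\Gamma$ and $s>0$, the Lipschitz condition shows that $x\,\delta_sp$ lies below $\Gamma$ on its line, hence outside $\Omega$. An integral curve of $X_1\pm\varepsilon X_j$ that starts in $\Omega$ can therefore never reach $\Gamma$. It follows that the distributions $\mu\pm\varepsilon X_j\one_\Omega$ are non-negative, so $X_j\one_\Omega=N_j\mu$ with $|N_j|\leq1/\varepsilon$.
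\end{proof}

\begin{remark}[Rescaling]\label{rem:scaling}
For $x\in\G$ and $r>0$, the map $y\mapsto\delta_{1/r}(x^{-1}y)$ takes $\Gamma$ to another intrinsic $\lambda$-Lipschitz graph. By~\eqref{eq:green}, it carries $\Omega$, $r^{-d}\mu$ and $N$ to the corresponding objects of the new graph. We use this to normalize $x=0$ or $r=1$.
\end{remark}

\subsection{Vertical hyperplanes}
For $\eta\in\R^m$ with $\eta_1=1$, put $\ell_\eta=\eta\cdot z$. Since $\ell_\eta(w\exp(sX_1))=\ell_\eta(w)+s$, the map $(\pi,\ell_\eta)\colon\G\to W\times\R$ is a measure-preserving diffeomorphism. For $u\in\Cc(\G)$, let $\cR_\eta u(s)$ be the integral of $u$ over $W\times\{s\}$ in these coordinates. Equivalently,
\[
\int_\G u\cdot(f\circ\ell_\eta)\d x=\int_\R(\cR_\eta u)f\d s\qquad(f\in\Cc(\R)).
\]
Integrating by parts, differentiating in $\eta$ and changing variables in this identity, we obtain
\begin{gather}
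\cR_\eta(X_iu)=\eta_i(\cR_\eta u)',\qquad \partial_{\eta_j}\cR_\eta u=-\big(\cR_\eta(z_ju)\big)'\quad(j\geq2),\label{eq:radon1}\\
\cR_\eta(Du)(s)=\cR_\eta u(s/2),\qquad \cR_\eta\check u(s)=\cR_\eta u(-s).\label{eq:radon2}
\end{gather}
Also, $\cR_\eta u$ is odd if $\overline u$ is odd. In the linear coordinates $w_l$ of $W$, fix $\theta(w)=\prod_l\theta_0(w_l)$, where $\theta_0\in\Cc(\R)$ is even and non-negative with integral one.

\begin{lemma}[Divergence equation along hyperplanes]\label{lem:division}
For $u\in\Cc(\G)$ and $\eta_1=1$, there is $a^\eta\in\Cc(\G)^m$, smooth in $\eta$, with
\[
u=\dv a^\eta+(\theta\circ\pi)\,(\cR_\eta u)\circ\ell_\eta\qquad\text{and}\qquad\eta\cdot a^\eta=0.
\]
If $u$ ranges over a bounded set and $\eta$ over $\cN$, then $a^\eta$ and each of its $\eta$-derivatives range over bounded sets.
\end{lemma}

\begin{proof}
Use the coordinates $(w,s)=(\pi,\ell_\eta)$. Put $u_0=u$ and
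\[
u_l=\theta_0(w_1)\cdots\theta_0(w_l)\int u\d w_1\cdots\mathrm{d}w_l.
\]
The function $u_{l-1}-u_l$ has integral zero in $w_l$, so it has a compactly supported primitive $v_l$ in this variable. Hence $u-\theta\otimes\cR_\eta u$ is the divergence, with respect to Lebesgue measure, of $\sum_lv_l\partial_{w_l}$. This field is tangent to the level sets of $\ell_\eta$.

The fields $Y_j=X_j-\eta_jX_1$, $2\leq j\leq m$, together with a fixed basis $(Y_j)_{j>m}$ of $[\g,\g]$, form a left-invariant frame of these level sets. Write our field as $\sum_jg_jY_j$. Its divergence is $\sum_jY_jg_j$. By Lemma~\ref{lem:algebra}~(1), each $Y_j$ with $j>m$ is a linear combination of iterated commutators of $Y_2,\dots,Y_m$. The coefficients can be taken smooth in $\eta$, since a smooth family of linear surjections has a smooth right inverse. Expanding the commutators, we find $\sum_jY_jg_j=\sum_{j=2}^mY_ja_j^\eta$, where $a_j^\eta$ is a combination of the $g_i$ and their derivatives. Put $a_1^\eta=-\sum_{j=2}^m\eta_ja_j^\eta$. Every step is smooth in $\eta$ and preserves bounded sets.
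\end{proof}

\section{Tangential gradient}\label{sec:T}

We now define a gradient on $\Gamma$ and attach to it the smoothing operators of~\cite{BHSTW}. The outcome is the summation principle in Proposition~\ref{prop:sum}.

\subsection{The operators $T$ and $T^*$}
For $f\in\Cc(\G)$ and $x\in\Gamma$, let $Tf(x)$ be the orthogonal projection of the matrix $N(x)\nabla f(x)^\top$ onto $\cA$. Thus,
\[
\langle Tf,\omega\rangle=N\cdot\omega\nabla f\quad(\omega\in\cA)\qquad\text{and}\qquad|Tf|\les|\nabla f|.
\]
The projection is what makes integration by parts possible. In $\He^n$, the space $\cA$ consists of the primitive $2$-vectors known from Rumin's complex~\cite{Rumin}.

\begin{lemma}\label{lem:closable}
The map $T$ induces a closable, densely defined operator from $\L^2(\mu)$ to $\L^2(\mu;\cA)$. Every $F\in\Cc(\G;\cA)$ belongs to $\dom(T^*)$, and $T^*F=-N\cdot\Div F$.
\end{lemma}

\begin{proof}
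For $\omega\in\cA$ we have $\sum_{i,j}\omega_{ij}X_iX_j=\frac12\sum_{i,j}\omega_{ij}[X_i,X_j]=0$. So $\dv\Div$ annihilates smooth $\cA$-valued functions, and~\eqref{eq:green} gives
\[
0=\int N\cdot\Div(fF)\d\mu=\int\langle Tf,F\rangle\d\mu+\int f\,N\cdot\Div F\d\mu.
\]
Since test functions are dense in $\L^2(\mu)$, this shows that $Tf$ depends only on the class of $f$ in $\L^2(\mu)$, and that $T$ has a densely defined adjoint given by the stated formula.
\end{proof}

From now on, $T$ denotes the closure.

\subsection{The operator $M$}
By von Neumann's theorem, $T^*T$ and $M:=TT^*$ are self-adjoint and non-negative.

\begin{definition}[Smoothing operators]
For $r>0$, put
\[
p_r=(1+r^2T^*T)^{-1},\qquad P_r=(1+r^2M)^{-1},\qquad Q_r=rT^*P_r.
\]
\end{definition}

The first item below is the intertwining relation of~\cite{BHSTW}.

\begin{lemma}\label{lem:smoothing}
\begin{enumerate}
\item $P_rTf=Tp_rf$ for $f\in\dom(T)$, and $p_rT^*F=T^*P_rF$ for $F\in\dom(T^*)$.
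\item $\|\sum_rQ_rF_r\|_2^2\les\sum_r\|F_r\|_2^2$ for finite sums over dyadic $r$.
\item $\|p_rE\|_1\leq\|E\|_1$ for $E\in\L^1(\mu)\cap\L^2(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) With $v=p_rf$, we have $r^2T^*Tv=f-v\in\dom(T)$. Applying $T$ gives $(1+r^2M)Tv=Tf$. For the second identity, exchange $T$ and $T^*$.

(2) By (1), $Q_r^*=rTp_r$. Hence $\|Q_r^*g\|_2^2=\langle r^2T^*Tp_r^2g,g\rangle$. The sum of $r^2s(1+r^2s)^{-2}$ over dyadic $r$ is bounded in $s\geq0$, so $\sum_r\|Q_r^*g\|_2^2\les\|g\|_2^2$ by the spectral theorem. The claim is the dual estimate.

(3) Let $v=p_rE$ and $\Theta(s)=s(s^2+\varepsilon^2)^{-1/2}$. The chain rule $T\Theta(f)=\Theta'(f)Tf$ extends from test functions to $\dom(T)$ by closedness and dominated convergence. Testing the equation for $v$ with $\Theta(v)$ yields
\[
\int v\,\Theta(v)\d\mu+r^2\int\Theta'(v)|Tv|^2\d\mu=\int E\,\Theta(v)\d\mu\leq\|E\|_1.
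\]
Drop the second term and let $\varepsilon\to0$.
\end{proof}

\begin{proposition}[Summation over scales]\label{prop:sum}
For finitely many dyadic $r$, let $f_r\in\dom(T)$ have the form $f_r=rT^*F_r+E_r$ with $F_r\in\dom(T^*)$ and $E_r\in\L^1(\mu)$. Then, for every ball $B$,
\[
\int_B\Big|\sum_rf_r\Big|\d\mu\les\mu(B)^{\frac12}\Big(\sum_r\|F_r\|_2^2+\|rTf_r\|_2^2\Big)^{\frac12}+\sum_r\|E_r\|_1.
\]
\end{proposition}

\begin{proof}
The two intertwining relations give
\[
f_r-p_rf_r=r^2T^*Tp_rf_r=Q_r(rTf_r)\qquad\text{and}\qquad p_rf_r=Q_rF_r+p_rE_r.
\]
Add these identities, sum in $r$, and use Lemma~\ref{lem:smoothing} (2) and (3).
\end{proof}

\section{Review on dyadic structures}\label{sec:dyadic}

Dyadic cubes serve a single purpose in our proof: they show that the bounded function $N$ is weakly close to a constant on most balls.

Since $\Gamma$ is Ahlfors regular, the construction of Hyt\"onen and Kairema~\cite{HK} provides finitely many \emph{dyadic systems} with the following properties. Each system is a sequence, indexed by $k\in\Z$, of successively finer Borel partitions of $\Gamma$. A cube $I$ of generation $k$ has \emph{size} $r(I)=\varrho^k$, where $\varrho\in(0,1)$ is fixed, and satisfies $\operatorname{diam}I\les r(I)$ and $\mu(I)\approx r(I)^d$. For $x\in\Gamma$ and $r>0$, the set $\Gamma\cap B(x,r)$ lies in a cube $I$ of one of the systems with $r\leq r(I)\leq C_0r$.

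\begin{definition}
A bounded Borel function $\alpha\geq0$ on $\Gamma\times2^{\Z}$ is a \emph{Carleson function} if
\[
\sum_{r\leq R}\int_{B(x_0,R)}\alpha(x,r)^2\d\mu(x)\les R^d\qquad(x_0\in\Gamma,\ R>0).
\]
\end{definition}

If $\alpha$ is a Carleson function and $A$ is a fixed dyadic number, then so is $\alpha(x,Ar)$. The next argument is modelled on the treatment of Euclidean Lipschitz graphs in~\cite{Tolsa}.

\begin{lemma}[Weak oscillation of the normal]\label{lem:alpha}
There is a Carleson function $\alpha$ such that for all $x\in\Gamma$ and dyadic $r$, some $\xi\in\cN$ satisfies
\[
\Big|\int u\,(N-\xi)\d\mu\Big|\les\alpha(x,r)\,r^{d+1}\|\nabla u\|_\infty\qquad(u\in\Cc(B(x,r))).
\]
\end{lemma}

\begin{proof}
Let $\Delta_JN$ be the martingale difference of $N$ on a cube $J$. For a cube $I$, put
\[
\alpha_I^2=\frac1{\mu(I)}\sum_{J}\frac{r(J)}{r(I)}\|\Delta_JN\|_2^2,
\]
where $J$ runs through $I$ and its descendants. Let $\alpha(x,r)$ be the sum of $\alpha_I$ over the boundedly many cubes $I\ni x$ with $r\leq r(I)\leq C_0r$. Orthogonality gives $\alpha_I\les1$. Summing a geometric series and using orthogonality once more in each system, we get
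\[
\sum_{r\leq R}\int_{B(x_0,R)}\alpha(x,r)^2\d\mu(x)\les\sum_{J\subseteq B(x_0,CR)}\|\Delta_JN\|_2^2\les R^d.
\]
Given $(x,r)$, take a cube $I\supseteq\Gamma\cap B(x,r)$ as above, and let $\xi\in\cN$ be the mean of $N$ over $I$. On $I$ we have $N-\xi=\sum_J\Delta_JN$, and each term has mean zero. Hence,
\[
\Big|\int u\,(N-\xi)\d\mu\Big|\les\|\nabla u\|_\infty\sum_Jr(J)\mu(J)^{\frac12}\|\Delta_JN\|_2\les\|\nabla u\|_\infty\,r(I)\mu(I)\,\alpha_I,
\]
by the Cauchy--Schwarz inequality and $\sum_Jr(J)\mu(J)\les r(I)\mu(I)$.
\end{proof}

\section{A flatness property}\label{sec:flat}

We measure the distance of $\Gamma$ to the vertical hyperplanes through $x\in\Gamma$ by
\[
\beta(x,r):=\min_{\xi\in\cN}\Big(\frac1{r^{d+2}}\int_{B(x,r)}\ell_\xi(x^{-1}y)^2\d\mu(y)\Big)^{\frac12}\les1.
\]
This section is devoted to the following result.

\begin{proposition}[Strong geometric lemma]\label{prop:flat}
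$\beta$ is a Carleson function.
\end{proposition}

\subsection{Averages over cylinders}
For $x\in\Gamma$, put $\theta_{x,r}(y)=r^{-d}\theta(\pi(\delta_{1/r}(x^{-1}y)))$. This function is constant on lines. By Remark~\ref{rem:scaling} and~\eqref{eq:bilip}, $\theta_{x,r}\mu$ is a probability measure supported in $B(x,Cr)$. Define
\[
N_{x,r}=\int\theta_{x,r}N\d\mu\in\cN,\qquad z_{x,r}=\int\theta_{x,r}\,z\d\mu,
\]
and note that $|z(x)-z_{x,r}|\les r$.

\begin{lemma}\label{lem:averages}
There is a dyadic $A$ such that, for dyadic $r$, $r'\in\{r,r/2\}$ and $x,y\in\Gamma$ with $\|x^{-1}y\|\leq r$,
\[
|N_{x,r}-N_{y,r'}|+\frac1r\big|N_{x,r}\cdot(z_{x,r}-z_{y,r'})\big|\les\alpha(x,Ar).
\]
\end{lemma}

\begin{proof}
Rescale to $x=0$ and $r=1$. The restrictions of the $\theta_{y,r'}$ to $W$ have integral one and form a bounded subset of $\Cc(W)$. Choose $\varphi\in\Cc(\R)$ equal to $1$ on an interval that contains all values of $\ell_\xi$, $\xi\in\cN$, on the supports of the measures $\theta_{y,r'}\mu$. The functions $u_{y,r'}=\theta_{y,r'}\cdot(\varphi\circ\ell_\xi)$, $\xi\in\cN$, form a bounded subset of $\Cc(\G)$.

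The difference $u=u_{0,1}-u_{y,r'}$ satisfies $\cR_\xi u=0$. By Lemma~\ref{lem:division}, $u=\dv a$ with $\xi\cdot a=0$ and $a$ in a bounded set. Take $A$, independent of $\xi$, such that all these functions are supported in $B(0,A)$. Now let $\xi$ be the vector given by Lemma~\ref{lem:alpha} for this ball, and put $\alpha=\alpha(0,A)$. Testing with $u_{0,1}$ and $u_{y,r'}$ yields $|N_{0,1}-\xi|+|N_{y,r'}-\xi|\les\alpha$.

We compute $\int_\Omega u$ in two ways. In the coordinates $(\pi,\ell_\xi)$,
\[
\int_\Omega u\d x=\int_W(\theta_{0,1}-\theta_{y,r'})(w)\int_{\ell_\xi(\Psi(w))}^\infty\varphi(s)\d s\d w=-\xi\cdot(z_{0,1}-z_{y,r'}),
\]
because the inner integral is a constant minus $\ell_\xi(\Psi(w))$. By~\eqref{eq:green},
\[
\int_\Omega u\d x=-\int a\cdot N\d\mu=-\int a\cdot(N-\xi)\d\mu=O(\alpha).
\]
Since $|z_{0,1}-z_{y,r'}|\les1$, we can replace $\xi$ by $N_{0,1}$ at the cost of another $O(\alpha)$.
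\end{proof}

\subsection{Proof of Proposition~\ref{prop:flat}}
Consider the bounded function $e(x,r)=r^{-1}|N_{x,r}\cdot(z(x)-z_{x,r})|$. We have
\begin{align*}
N_{x,r}\cdot(z(x)-z_{x,r})={}&N_{x,r/2}\cdot(z(x)-z_{x,r/2})+(N_{x,r}-N_{x,r/2})\cdot(z(x)-z_{x,r/2})\\
&+N_{x,r}\cdot(z_{x,r/2}-z_{x,r}),
\end{align*}
so Lemma~\ref{lem:averages} gives $e(x,r)\leq\frac12e(x,r/2)+C\alpha(x,Ar)$. Iteration and the Cauchy--Schwarz inequality lead to $e(x,r)^2\les\sum_{i\geq0}2^{-i}\alpha(x,2^{-i}Ar)^2$. Thus, $e$ is a Carleson function.

For $y\in\Gamma\cap B(x,r)$, split $z(y)-z(x)$ into $z(y)-z_{y,r}$, $z_{y,r}-z_{x,r}$ and $z_{x,r}-z(x)$. Another application of Lemma~\ref{lem:averages} shows
\[
\frac1r\big|N_{x,r}\cdot(z(y)-z(x))\big|\les e(y,r)+\alpha(x,Ar)+e(x,r).
\]
Using $\xi=N_{x,r}$ as a competitor, we conclude
\[
\beta(x,r)^2\les\alpha(x,Ar)^2+e(x,r)^2+r^{-d}\int_{B(x,r)}e(y,r)^2\d\mu(y).
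\]
The claim follows from Fubini's theorem. \qed

\section{Reduction to a testing estimate}\label{sec:reduction}

We cut the kernel into pieces with additional cancellation. Given a bounded set $\cB\subseteq\Cc(\G)$, call $k$ \emph{balanced} if
\begin{equation}\label{eq:balanced}
k=(1-\tfrac12D)(1-\tfrac12D^{-1})\kappa\qquad\text{for some }\kappa\in\cB\text{ with }\overline\kappa\text{ odd}.
\end{equation}
As in Richardson extrapolation, the two factors remove unwanted moments. We will see this in Lemma~\ref{lem:kernel}.

\begin{proposition}[Reduction to a testing estimate]\label{prop:reduction}
The first assertion of Theorem~\ref{thm:main} follows if, for every bounded set $\cB$,
\begin{equation}\label{eq:TE}\tag{TE}
\int_{B(x_0,R)}\Big|\sum_{2^j\leq R}\mu*D^jk_j\Big|\d\mu\les R^d
\end{equation}
holds uniformly for $x_0\in\Gamma$, $R>0$ and finite families $(k_j)_j$ of balanced functions.
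\end{proposition}

We use the $T(1)$ theorem on the Ahlfors regular space $(\Gamma,\mu)$ in the following form~\cite{DJS,Christ}. Let $S$ be an integral operator with a bounded kernel that vanishes far from the diagonal. Suppose that the kernel satisfies the standard size and smoothness estimates of dimension $d$, and that $S1,S^*1\in\mathrm{BMO}(\mu)$. Suppose also that, for each $\gamma\in(0,1]$, we have $|\langle Sf,g\rangle|\les_\gamma R^d$ whenever $f,g$ are supported in one ball of radius $R$, are bounded by $1$, and have $\gamma$-H\"older seminorm at most $R^{-\gamma}$. Then the norm of $S$ on $\L^2(\mu)$ is controlled by the constants in the kernel, BMO and weak boundedness estimates.

\begin{proof}
We may assume that $\cB$ is invariant under $\kappa\mapsto\check\kappa$.

\textbf{Step 1}: Finite sums $S=\sum_jS_{D^jk_j}$ with balanced $k_j$ are uniformly bounded.

The $j$th kernel is $O(2^{-jd})$ and vanishes unless $\|y^{-1}x\|\les2^j$. Since $k(y^{-1}x)=\check k(x^{-1}y)$, it has Lipschitz constant $O(2^{-j(d+1)})$ in each variable. This gives the standard estimates. Put $h_j=\mu*D^jk_j$ and $B=B(x_0,R)$. For $x\in\Gamma\cap B$ and $2^j>R$, we have $|h_j(x)-h_j(x_0)|\les R2^{-j}$. Together with~\eqref{eq:TE}, this bounds $S1=\sum_jh_j$ in BMO. The same applies to $S^*1$, as $\check k_j$ is balanced. Finally, if $f$ is a normalized $\gamma$-H\"older function supported in $B$, then
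\[
S_{D^jk_j}f=\begin{cases}fh_j+O\big((2^j/R)^\gamma\big)&(2^j\leq R),\\ O\big((R/2^j)^d\big)&(2^j>R).\end{cases}
\]
So weak boundedness also follows from~\eqref{eq:TE}, and the $T(1)$ theorem applies.

\textbf{Step 2}: The same holds for $\sum_jS_{D^j\kappa_j}$ if $\kappa_j\in\cB$ and $\overline{\kappa_j}$ is odd.

Define $k_j$ from $\kappa_j$ by~\eqref{eq:balanced}, that is, $k_j=(\frac54-\frac12D-\frac12D^{-1})\kappa_j$. The numbers $c_i=\frac432^{-|i|}$ satisfy $\frac54c_i-\frac12c_{i-1}-\frac12c_{i+1}=\delta_{i0}$. The operators $S_{D^i\kappa_j}$ are uniformly bounded by Schur's test, so we may rearrange to get
\[
\sum_jS_{D^j\kappa_j}=\sum_{i\in\Z}c_i\sum_jS_{D^{j+i}k_j}.
\]
Step~1 bounds each inner sum.

\textbf{Step 3}: Decomposition of $K$.

The kernels $K_j=D^{-j}K$ obey the same estimates as $K$. Let $g_j$ be the even part of $\overline{(1-\chi)K_j}$. It vanishes for $|z|\geq2$, because $\overline{K_j}$ is odd. Differentiation under the integral shows that the $g_j$ are bounded in $\Cc(\R^m)$. Fix a test function $\vartheta$ of the variable $t$ with integral one, and put
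\[
U_j=(1-\chi)K_j-g_j\otimes\vartheta,\qquad\kappa_j=U_j-DU_{j+1}.
\]
Then $\overline{U_j}$ is odd and $U_j=K_j$ outside a fixed ball. Consequently, the $\kappa_j$ form a bounded subset of $\Cc(\G)$ and $\overline{\kappa_j}$ is odd. Moreover,
\[
\sum_{j=i}^{l-1}D^j\kappa_j=D^iU_i-D^lU_l,\qquad\|D^lU_l\|_\infty\les2^{-ld}.
\]
Apply Step~2 to $f\in\L^1(\mu)\cap\L^2(\mu)$ and let $l\to\infty$. By Fatou's lemma, $S_{D^iU_i}$ is bounded uniformly in $i$. For $2^i\leq\varepsilon<2^{i+1}$, the kernel of $S_K^\varepsilon-S_{D^iU_i}$ is dominated by a multiple of $\varepsilon^{-d}\one_{B(0,C\varepsilon)}$. So $K$ is bounded on $\Gamma$ by Schur's test. The $\L^p$-estimate for the maximal truncation now follows from the Calder\'on--Zygmund theorem and Cotlar's inequality~\cite{Christ}.
\end{proof}

\section{Principal part in divergence form}\label{sec:principal}

Throughout this section, $k$ is balanced. We first write $k$ as a divergence along each hyperplane, up to a quadratic error. Then we let the hyperplane follow the graph.

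\subsection{Splitting of the kernel}

\begin{lemma}\label{lem:kernel}
For $\eta_1=1$, there are $b^\eta\in\Cc(\G;\cA)$ and $c^\eta\in\Cc(\G)$, smooth in $\eta$, with the following properties for $\eta\in\cN$.
\begin{enumerate}
\item $b^\eta$, $c^\eta$ and each of their $\eta$-derivatives lie in bounded sets that do not depend on $k$ and $\eta$.
\item $k=\eta\cdot\Div b^\eta+c^\eta$ and $|c^\eta|\les\ell_\eta^2$.
\item $\cR_\eta u(0)=0$ if $u$ is any of $k$, $X_ik$, $b^\eta$, $X_ib^\eta$, $X_iX_jb^\eta$, $\partial_{\eta_l}b^\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $k_0=(1-\frac12D^{-1})\kappa$. By~\eqref{eq:radon2}, $\cR_\eta k_0(s)=\cR_\eta\kappa(s)-\frac12\cR_\eta\kappa(2s)$. As $\cR_\eta\kappa$ is odd,
\begin{equation}\label{eq:double-zero}
\cR_\eta k_0(0)=(\cR_\eta k_0)'(0)=0\qquad\text{for all $\eta$ with $\eta_1=1$}.
\end{equation}
Lemma~\ref{lem:division} gives $k_0=\dv a^\eta+c_0^\eta$, where $c_0^\eta=(\theta\circ\pi)(\cR_\eta k_0)\circ\ell_\eta=O(\ell_\eta^2)$. Define
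\[
b^\eta=-(1-D)\Pi_\eta a^\eta,\qquad c^\eta=(1-\tfrac12D)c_0^\eta.
\]
Then (1) is clear. Skew-symmetry, $\eta\cdot a^\eta=0$ and $X_iD=\frac12DX_i$ yield
\[
\eta\cdot\Div b^\eta=-\dv(b^\eta\eta)=\dv(1-D)a^\eta=(1-\tfrac12D)\dv a^\eta,
\]
which proves (2).

For (3), let $j\geq2$ and write $z_jk_0=\dv(z_ja^\eta)-a_j^\eta+z_jc_0^\eta$. The transform $\cR_\eta$ annihilates the first term by~\eqref{eq:radon1} and $\eta\cdot a^\eta=0$. It annihilates the last term since $\theta$ is even. Using~\eqref{eq:radon1} again, we obtain
\[
(\cR_\eta a_j^\eta)'=-\big(\cR_\eta(z_jk_0)\big)'=\partial_{\eta_j}\cR_\eta k_0.
\]
By~\eqref{eq:double-zero}, the first and second derivatives of $\cR_\eta a_j^\eta$ vanish at $0$. The same is true for $a_1^\eta=-\sum_{j\geq2}\eta_ja_j^\eta$. Therefore,
\[
\cR_\eta b^\eta(s)=-\Pi_\eta\big(\cR_\eta a^\eta(s)-\cR_\eta a^\eta(s/2)\big)=O(s^3).
\]
Also $\cR_\eta k(s)=O(s^2)$ by~\eqref{eq:double-zero}. In view of~\eqref{eq:radon1}, this settles all cases but the last. Finally, $\partial_{\eta_l}b^\eta$ has the form $(1-D)v$ with a test function $v$, and $\cR_\eta((1-D)v)(0)=0$ by~\eqref{eq:radon2}.
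\end{proof}

\subsection{Smoothed normal and height}
On $\Gamma$ we have $\mu*\chi\approx1$. Hence, the averages $[f]=((f\mu)*\chi)/(\mu*\chi)$ are smooth in a neighbourhood of $\Gamma$. There, we define
\[
\widetilde N=[N],\qquad\tau=\widetilde N\cdot(z-[z]).
\]
Both are compatible with left translations, and $\widetilde N$ takes values in the convex set $\cN$. If $\Gamma$ is the hyperplane $\{\ell_\xi=0\}$, then $\widetilde N=\xi$ and $\tau=\ell_\xi$.

\begin{lemma}\label{lem:comparison}
Let $\cB'\subseteq\Cc(\G)$ be bounded. There is a dyadic $A$ such that the members of $\cB'$ are supported in $B(0,A)$ and the following holds at every $x\in\Gamma$, with $\beta=\beta(x,A)$ and $\eta=\widetilde N(x)$.
\begin{enumerate}
\item $|\tau|+|\nabla\tau-\widetilde N|+|\nabla\widetilde N|+|\nabla^2\widetilde N|\les\beta$.
\item $\int_{B(x,A)}\ell_\eta(y^{-1}x)^2\d\mu(y)\les\beta^2$.
\item $|(\mu*u)(x)-\cR_\eta u(0)|\les\beta$ for $u\in\cB'$.
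\end{enumerate}
\end{lemma}

\begin{proof}
Add $\chi$ and its horizontal derivatives of order at most two to $\cB'$. Let all supports lie in $B(0,\rho)$, and take $A\geq2(1+\lambda)\rho$. Translate to $x=0$ and let $\xi$ be a minimizer for $\beta(0,A)$.

On the line through $w\in W$, the sets $\Omega$ and $\{\ell_\xi>0\}$ differ by an interval of length $|\ell_\xi(\Psi(w))|$. If this line meets $B(0,\rho)$, then $\Psi(w)\in B(0,A)$ by~\eqref{eq:bilip}. So the symmetric difference of the two sets within $B(0,\rho)$ has measure at most $\int_{B(0,A)}|\ell_\xi|\d\mu\les\beta$. For $u\in\cB'$, we deduce from~\eqref{eq:green},~\eqref{eq:radon1} and~\eqref{eq:radon2} that
\[
\big((N\mu)*u\big)(0)=-\int_\Omega\nabla\check u\d x=-\int_{\{\ell_\xi>0\}}\nabla\check u\d x+O(\beta)=\xi\,\cR_\xi u(0)+O(\beta).
\]
Since $N_1=\xi_1=1$, it follows that
\begin{equation}\label{eq:compare}
(\mu*u)(0)=\cR_\xi u(0)+O(\beta),\qquad\big(((N-\xi)\mu)*u\big)(0)=O(\beta).
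\end{equation}
By the second estimate and the quotient rule, $\widetilde N-\xi=[N-\xi]$ and its horizontal derivatives of order at most two are $O(\beta)$ at $0$. In particular, $|\eta-\xi|\les\beta$. This gives (2), and (3) follows from~\eqref{eq:compare} because $\cR_\eta u(0)$ is Lipschitz in $\eta$. To finish (1), write
\[
\tau=\ell_\xi-[\ell_\xi]+(\widetilde N-\xi)\cdot(z-[z]).
\]
At $0$, the last two terms and their gradients are $O(\beta)$, whereas $\ell_\xi=0$ and $\nabla\ell_\xi=\xi$.
\end{proof}

\subsection{Construction of the vector field}

\begin{proposition}\label{prop:principal}
There is a dyadic $A$ with the following property. Let $k$ be balanced, $r=2^j$ and $h=\mu*D^jk$. Then there is a smooth $\cA$-valued function $F$ in a neighbourhood of $\Gamma$ such that, on $\Gamma$,
\[
|h|+r|\nabla h|+|F|\les\beta(\cdot,Ar)\qquad\text{and}\qquad|h-rN\cdot\Div F|\les\beta(\cdot,Ar)^2.
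\]
\end{proposition}

\begin{proof}
Rescale to $r=1$. Let $\cB'$ contain all balanced $k$, the associated $c^\eta$ and entries of $b^\eta$ for $\eta\in\cN$, and their horizontal and $\eta$-derivatives up to total order two. Take $A$ from Lemma~\ref{lem:comparison}. Near $\Gamma$, define
\[
G(x)=(\mu*b^\eta)(x)\big|_{\eta=\widetilde N(x)},\qquad V=he_1-\Div G,\qquad F=G+\tau\,\Pi_{\widetilde N}V,
\]
where $e_1$ is the first unit vector of $\R^m$. All estimates below are taken at a fixed point $x\in\Gamma$, with $\eta=\widetilde N(x)$ and $\beta=\beta(x,A)\les1$.

\textbf{Step 1}: First-order terms.

By Lemma~\ref{lem:comparison} (3), we have $\mu*u=O(\beta)$ for each $u$ listed in Lemma~\ref{lem:kernel} (3). For $l\leq2$, the chain rule expresses $\nabla^lG$ as $\mu*\nabla^lb^\eta$ plus bounded multiples of $\nabla\widetilde N$ and $\nabla^2\widetilde N$. With Lemma~\ref{lem:comparison} (1), we conclude
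\begin{equation}\label{eq:first-order}
|h|+|\nabla h|+|G|+|V|+|\nabla V|\les\beta.
\end{equation}
The first claim follows.

\textbf{Step 2}: The normal component of $V$ is of second order.

The chain rule and Lemma~\ref{lem:kernel} (2) give
\[
\eta\cdot V=\mu*c^\eta-\sum_{i,j}\sum_{l\geq2}\eta_i\,(X_j\widetilde N_l)\,\big(\mu*\partial_{\eta_l}b^\eta_{ij}\big).
\]
The first term is $O(\beta^2)$ by Lemma~\ref{lem:comparison} (2). Each of the others contains two factors that are $O(\beta)$. Hence, $\eta\cdot V=O(\beta^2)$.

\textbf{Step 3}: The term with $\tau$ accounts for the tangential component.

By Step~2 and Lemma~\ref{lem:algebra} (2), $(\Pi_\eta V)\eta=V+O(\beta^2)$. Using~\eqref{eq:first-order} and Lemma~\ref{lem:comparison} (1), we obtain
\[
\Div(\tau\,\Pi_{\widetilde N}V)=(\Pi_\eta V)\eta+(\Pi_\eta V)(\nabla\tau-\eta)+\tau\Div(\Pi_{\widetilde N}V)=V+O(\beta^2).
\]
Thus, $\Div F=he_1+O(\beta^2)$. Take the inner product with $N$ and recall that $N_1=1$.
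\end{proof}

\section{Testing estimate and a first conclusion}\label{sec:conclusion}

We combine Sections~\ref{sec:T},~\ref{sec:flat} and~\ref{sec:principal} to prove~\eqref{eq:TE}, and then deduce all positive statements from the introduction.

\subsection{Boundedness of the singular integrals}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:main}]
Assumption (H) holds by Lemma~\ref{lem:quotient}, and by Proposition~\ref{prop:reduction} it suffices to verify~\eqref{eq:TE}. Let $B=B(x_0,R)$ and $\psi(x)=\chi_R(x_0^{-1}x)$. For $r=2^j\leq R$, put $h_r=\mu*D^jk_j$ and $\beta_r=\beta(\cdot,Ar)$, and let $F_r$ be given by Proposition~\ref{prop:principal}.

The function $f_r=\psi h_r$ lies in $\Cc(\G)$, and $\psi F_r$ agrees near $\Gamma$ with an element of $\Cc(\G;\cA)$. By Lemma~\ref{lem:closable} and the product rule, $f_r=rT^*(-\psi F_r)+E_r$, where
\[
E_r=\psi\,(h_r-rN\cdot\Div F_r)-rN\cdot F_r\nabla\psi.
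\]
Since $|\nabla\psi|\les1/R$, Proposition~\ref{prop:principal} yields
\[
|\psi F_r|+r|Tf_r|\les\beta_r\one_{2B},\qquad|E_r|\les\Big(\beta_r^2+\frac rR\Big)\one_{2B}.
\]
We have $\sum_{r\leq R}\int_{2B}\beta_r^2\d\mu\les R^d$ by Proposition~\ref{prop:flat}. As $f_r=h_r$ on $B$, Proposition~\ref{prop:sum} gives $\int_B|\sum_rh_r|\d\mu\les R^d$.
\end{proof}

\begin{proof}[Proof of the positive half of Theorem~\ref{thm:riesz}]
The function $X_j\Phi$ is homogeneous of degree $-d$ and smooth off the origin, so it is a smooth kernel. We show that $\overline{X_j\Phi}$ is odd.

If $m=2$, then (H) forces $\G=\R^2$ and $d=1$. Hence $m\geq3$, and $\Phi$ is integrable on each slab $\{|z|\leq C\}$. Since the sub-Laplacian is self-adjoint, $\Phi(-x)=\Phi(x)$, so $\overline\Phi$ is even. Test $X_j\Phi$ against $(\varphi\circ z)\chi_R$ with $\varphi\in\Cc(\R^m\setminus\{0\})$ and integrate by parts. Letting $R\to\infty$ and using $|\nabla\chi_R|\les1/R$, we find $\overline{X_j\Phi}=\partial_j\overline\Phi$ away from the origin. This function is odd, so Theorem~\ref{thm:main} applies.
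\end{proof}

\subsection{Removable sets}
The following duality argument goes back to Davie and \O ksendal~\cite{DO}. See~\cite{CFO} for its use in $\He^1$.

\begin{proof}[Proof of Corollary~\ref{cor:removable}]
Ahlfors regularity implies $\mu(Z)>0$. Put $K_\varepsilon=(1-\chi_\varepsilon)\nabla\Phi$ and $S=S_{K_\varepsilon}$. By Theorem~\ref{thm:riesz}, $S$ is a Calder\'on--Zygmund operator with bounds independent of $\varepsilon$. Let $C_1$ be a uniform weak type $(1,1)$ bound for $S^*$. Consider the weakly compact convex set $\mathcal C$ of all $f$ with $0\leq f\leq\one_Z$ and $\int f\d\mu\geq\mu(Z)/2$.

We claim that some $f_\varepsilon\in\mathcal C$ satisfies $|Sf_\varepsilon|\leq2C_1$ on $\Gamma$. Otherwise, the Hahn--Banach theorem strictly separates $S\mathcal C$ from the closed convex set $\{v\in\L^2(\mu)^m:|v|\leq2C_1\}$. This gives $g\neq0$ with $2C_1\|g\|_1<\langle f,S^*g\rangle$ for all $f\in\mathcal C$. But the indicator function of $Z\cap\{|S^*g|\leq2C_1\|g\|_1/\mu(Z)\}$ belongs to $\mathcal C$ and violates this inequality.

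By Cotlar's inequality, all truncations of $Sf_\varepsilon$ are uniformly bounded on $\Gamma$. For $x\notin\Gamma$, the kernel estimates show that $((f_\varepsilon\mu)*K_\varepsilon)(x)$ differs by $O(1)$ from the truncation at radius $2\operatorname{dist}(x,\Gamma)$, evaluated at a nearest point of $\Gamma$. Let $f\in\mathcal C$ be a weak limit of $f_\varepsilon$ along a sequence $\varepsilon\to0$. Then $(f\mu)*\nabla\Phi$ is bounded off the Lebesgue null set $\Gamma$. This locally integrable function is the distributional horizontal gradient of $u=(f\mu)*\Phi$. Hence $u$ has a Lipschitz representative. Finally, $-\sum_iX_i^2u=f\mu$ is non-zero and supported in $Z$.
\end{proof}

\section{Necessity of the assumptions}\label{sec:necessity}

It remains to prove the converse statements. Assumption (H) is no longer in force. It was not used in Lemma~\ref{lem:graph}.

\subsection{The condition on the kernel}

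\begin{proof}[Proof of the second assertion of Theorem~\ref{thm:main}]
For $\eta_1=1$, the subgroup $\Gamma=\{\ell_\eta=0\}$ is an intrinsic Lipschitz graph, and $\mu$ is a multiple of Lebesgue measure on it. Use the coordinates $x=\delta_r(v,t)$ with unit vectors $v\perp\eta$. By homogeneity, for some $c_\eta>0$,
\[
\int_{1<\|x\|\leq\rho}K\d\mu=c_\eta\log\rho\int_{\mathbb S^{m-1}\cap\eta^\perp}\overline K(v)\d v.
\]
The left-hand side is the value of $(S_K^1-S_K^\rho)\one_{B(0,2\rho)}$ throughout $\Gamma\cap B(0,\rho)$, so it stays bounded as $\rho\to\infty$. By continuity in $\eta$, the integral of $\overline K$ over every great subsphere vanishes. Funk's theorem~\cite{Helgason} states that a continuous function on the sphere with this property is odd.
\end{proof}

\subsection{The condition on the group}
We use the theorem of Chousionis, Li and Young~\cite{CLY-Riesz}: \emph{there is an intrinsic Lipschitz graph $\Gamma_0\subseteq\He^1$ on which the Riesz kernel $\nabla\Phi_0$ of $\He^1$ is not bounded.} We lift it by the transference method of Coifman and Weiss~\cite{CW}.

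\begin{proof}[Proof of the negative half of Theorem~\ref{thm:riesz}]
Let $q\colon\G\to\He^1$ and the basis be as in Lemma~\ref{lem:quotient}. The map $q$ is $1$-Lipschitz, preserves $z_1$, commutes with $\pi$, and maps each line bijectively onto a line. Hence $\Gamma=q^{-1}(\Gamma_0)$ is an intrinsic Lipschitz graph with $\Omega=q^{-1}(\Omega_0)$.

Let $q_*u$ be the density of the image of $u\d x$ under $q$. It is obtained by integration over the fibres, which have homogeneous dimension $d-3$. On test functions, $q_*$ commutes with $X_1$, with inversion and with left translations. So~\eqref{eq:green} gives $\int u\d\mu=\int q_*u\d\mu_0$. Therefore, for $k\in\Cc(\G)$ and $f\in\Cc(\He^1)$,
\[
S_k(f\circ q)=(S_{q_*k}f)\circ q.
\]
We have $q_*(\chi_R^2)=R^{d-3}q_*(\chi^2)\circ\delta_{1/R}$. Thus, as $R\to\infty$, every $g\in\Cc(\He^1)$ satisfies
\[
R^{3-d}\|\chi_R\,(g\circ q)\|_{\L^2(\mu)}^2\to c\,\|g\|_{\L^2(\mu_0)}^2,\qquad c=q_*(\chi^2)(0)>0.
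\]
For fixed $k$ and $f$, the commutator $S_k(\chi_R\,(f\circ q))-\chi_RS_k(f\circ q)$ is $O(1/R)$ and is supported in a set of measure $O(R^{d-3})$. Letting $R\to\infty$, we obtain $\|S_{q_*k}\|\leq\|S_k\|$ for the operator norms on $\L^2(\mu_0)$ and $\L^2(\mu)$.

By homogeneity, $\Phi$ and $\nabla\Phi$ are integrable on preimages of compact sets. Test against $(f\circ q)\chi_R$ and let $R\to\infty$. This shows that $q_*\Phi$ is a fundamental solution on $\He^1$ and that $q_*X_j\Phi=X_jq_*\Phi$ for $j=1,2$. As $q_*\Phi$ is homogeneous of degree $-2$, it equals $\Phi_0$. Consequently, $L_\varepsilon=q_*((1-\chi_\varepsilon)X_j\Phi)$ coincides with $X_j\Phi_0$ outside $B(0,2\varepsilon)$, and $|L_\varepsilon|\les\varepsilon^{-3}$ everywhere.

Suppose that $\nabla\Phi$ were bounded on $\Gamma$. By Schur's test, the operators $S_k$ with $k=(\chi_\rho-\chi_\varepsilon)X_j\Phi$ would be bounded uniformly in $0<\varepsilon<\rho$. Since $q_*k=L_\varepsilon-L_\rho$, we could transfer this bound to $\Gamma_0$ and let $\rho\to\infty$ to bound $S_{L_\varepsilon}$ uniformly. Another application of Schur's test would show that $\nabla\Phi_0$ is bounded on $\Gamma_0$, a contradiction.
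\end{proof}

\end{document}
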